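# Bi-Lipschitz structure of conformal metrics with $L^{n/2}$-bounded scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldana, Carron and Tapie proved that a conformal metric whose scalar curvature is locally small in $L^{n/2}$ has a strong $A_\infty$ volume density and is uniformly bi-Hölder to the background metric. We replace smallness by the sharp spherical threshold, imposed only on the positive part of the curvature, and we obtain a uniformly bi-Lipschitz diffeomorphism. Under an arbitrary $L^{n/2}$ bound, we show that the metric is uniformly bi-Lipschitz to an explicit model with finitely many bubbles, with a sharp bound on their number. A main step is that, in every dimension, $e^{nf}$ is comparable to a quasiconformal Jacobian whenever $\nabla f\in L^n$.

## 1. Introduction

Let $(M^n,g_0)$ be a closed connected Riemannian manifold, scaled to have diameter $1$. The distance $d$, the volume $\mu$, balls, gradients and $L^p$ norms refer to $g_0$ unless indicated otherwise. We assume $n\ge3$ whenever curvature is discussed. Put
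$$Y=n(n-1)\operatorname{vol}(\mathbb S^n)^{2/n},$$
the $L^{n/2}$ norm of the scalar curvature of the round sphere. For a smooth metric $g=e^{2f}g_0$ with scalar curvature $S_g$, let $\nu_g(Z)=\int_Z(S_g)_+^{n/2}d\mu_g$. Given $\Lambda,R,\delta>0$ and an integer $N\ge0$, consider the conditions

- **(I)** $\int_M|S_g|^{n/2}d\mu_g\le\Lambda$;
- **(II$_N$)** $\nu_g(Z)\le (N+1)Y^{n/2}-\delta$ whenever $Z$ is a union of $N+1$ balls of radius $R$.

Following David and Semmes [DS], $e^{nf}$ is a *strong $A_\infty$ weight* if $\mu_g$ is doubling on $g_0$-balls and $d_g(x,y)^n$ is comparable to $\mu_g(B(x,d(x,y)))$.

### Previous results

Aldana, Carron and Tapie [ACT, Theorem 1.2] proved that (I) and (II$_0$) make $e^{nf}$ a uniform $A_\infty$ weight. Their main result [ACT, Theorem 1.3] assumes more, namely that $\int_{B(x,R)}|S_g|^{n/2}d\mu_g$ is below a small constant $\Lambda_0(g_0)$ for all $x$. It concludes that $e^{nf}$ is uniformly strong $A_\infty$ and that, after normalizing the volume, $d_g$ and $d$ are uniformly bi-Hölder. They left open whether (I) and (II$_0$) suffice.

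Dong, Li and Xu [DLX], also under local smallness, proved weak compactness in $W^{2,q}$ for $q<n/2$ and identified the limit distance. Li and Zhou [LZ] obtained bubble-tree convergence under $L^p$ bounds on $S_g$ with $p>n/2$.

Bi-Lipschitz parametrizations are known under integral bounds on Gauss curvature [BL] and on $Q$-curvature [BHS2, Wa, CPY]. For $f$ in a critical Sobolev space, Bonk, Heinonen and Saksman [BHS1] proved that $e^{nf}$ is strong $A_\infty$ in all dimensions, and comparable to a quasiconformal Jacobian when $n=2$.

### New results

Write $g\asymp_L g'$ if $L^{-2}g\le g'\le L^2g$.

**Theorem A.** *Suppose $g=e^{2f}g_0$ satisfies (I) and (II$_0$), and $\mu_g(M)=\mu(M)$. With constants depending only on $g_0,\Lambda,R,\delta$:*

1. *there is a diffeomorphism $\Phi$ of $M$, isotopic to the identity, with $g\asymp_L\Phi^*g_0$;*
2. *$\|f\|_{W^{2,n/2}}+\|\nabla f\|_n\le C$;*
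3. *$e^{nf}$ is a strong $A_\infty$ weight, and $C_\alpha^{-1}d^{1/\alpha}\le d_g\le C_\alpha d^\alpha$ for every $\alpha\in(0,1)$.*

In particular, every Gromov–Hausdorff limit of such metrics is $L$-bi-Lipschitz homeomorphic to $(M,g_0)$. One cannot take $\Phi=\mathrm{id}$, because $f$ need not be uniformly bounded [ACT, Example 2].

Theorem A(1) extends beyond the threshold. A *model with $m$ bubbles* is a metric $g_U=U^{4/(n-2)}g_0$ with
$$U=a_0+\sum_{j=1}^m a_j\bigl(\rho_j+d(\cdot,y_j)\bigr)^{2-n},\qquad a_j>0,\quad 0<\rho_j\le1,\quad y_j\in M .$$

**Theorem B.** *If $g$ satisfies (I) and (II$_N$), there are a model $g_U$ with at most $N$ bubbles and a diffeomorphism $\Phi$, isotopic to the identity, such that*
$$g\asymp_L\Phi^*g_U,\qquad L=L(g_0,\Lambda,R,\delta,N).$$
*For every $N\ge 0$, the statement is false with $\delta=0$.*

Condition (I) implies (II$_N$) with $N=\lfloor\Lambda/Y^{n/2}\rfloor$ and $\delta=(N+1)Y^{n/2}-\Lambda$. So Theorem B describes all conformal metrics with a given $L^{n/2}$ bound, without any smallness assumption.

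Both theorems rest on the next one, which to my knowledge is new for $n\ge3$.

**Theorem C.** *Let $n\ge2$ and $E=\|\nabla f\|_n$.*

*(a) If $f\in C^\infty(M)$ has mean zero, there is a diffeomorphism $\Phi$, isotopic to the identity, with $e^{2f}g_0\asymp_L\Phi^*g_0$ and $\log L\le C(g_0)(E+E^n)$.*

*(b) If $f\in W^{1,n}_{\rm loc}(\mathbb R^n)$ and $E<\infty$, there is a quasiconformal homeomorphism $\Phi$ of $\mathbb R^n$ such that almost everywhere the singular values of $D\Phi$ lie in $[L^{-1}e^f,Le^f]$, with $\log L\le C(n)(E+E^n)$. In particular, its Jacobian is comparable to $e^{nf}$.*

The following corollary strengthens [ACT, Theorem 1.6 and Corollary 1.7], which give the strong $A_\infty$ property and the isoperimetric inequality under the same hypotheses.

**Corollary D.** *A smooth conformal metric on $\mathbb R^n$, $n\geq 3$, with infinite volume and $\int|S_g|^{n/2}d\mu_g<\infty$ is bi-Lipschitz equivalent to Euclidean space.*

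### Sources and conventions

Constructing quasiconformal maps by flows goes back to Reimann [Re], and was applied to the Jacobian problem in [BHS2]. Our vector fields come from a variant of the circulation inequality of Bourgain, Brezis and Mironescu [BBM]. We prove it by a discrete form of the curve surgery of Hernandez and Spector [HS]. The covering argument in Lemma 2.1 adapts one from [BHS1, ACT]. Section 4 begins with estimates from [ACT] and uses Hedberg's splitting of a Riesz potential. The covering in §5.1 is the one in Rozenblum's proof of the Cwikel–Lieb–Rozenblum bound.

We write $\Delta=\operatorname{div}\nabla$ and $2^*=2n/(n-2)$, and $\langle\phi\rangle_B$ for the mean of $\phi$ over $B$. Positive constants $c,C$, and those implicit in $\approx$, depend only on the data of the statement being proved.

## 2. Vector fields with almost prescribed derivative

Let $\tau>0$. Call a smooth function $h$ on a domain *$\tau$-thin* if
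$$\int_{\{a<h<a+\tau\}}|\nabla h|^n\le\tau^n\qquad\text{for all }a\in\mathbb R. \tag{2.1}$$
Recall that $\nabla h=0$ almost everywhere on each level set. Hence, if (2.1) holds with right side $A\tau^n$ for a positive integer $A$, then $h$ is $A\tau$-thin.

**Lemma 2.1.** *Let $h$ be $\tau$-thin on a closed ball $B\subset\mathbb R^n$ of radius $r$, and let $h_*$ be a median of $h$ on $B$ for Lebesgue measure. If $\sigma$ is a measure on $B$ with $\sigma(B(x,s))\le s$ for all $x,s$, then*
$$\int_B|h-h_*|\,d\sigma\le C\tau r.$$

*Proof.* By scaling, assume $r=\tau=1$ and $h_*=0$. For an integer $k\ge1$ let $\psi=\min(h_+,k)/k$. It vanishes on at least half of $B$, and
$$\int_B|\nabla\psi|^n\le k^{1-n}\le k^{-1}.$$
If $h(x)\ge k$, the potential estimate [GT, Lemma 7.16] and Hölder's inequality give
$$1\le C\int_B\frac{|\nabla\psi(y)|}{|x-y|^{n-1}}\,dy\le C\sum_{i\ge0}\|\nabla\psi\|_{L^n(B\cap B(x,2^{1-i}))}.$$
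So there is $s\le2$ with $\int_{B\cap B(x,s)}|\nabla\psi|^n\ge cs^{1/2}$. By Vitali's lemma, choose disjoint such balls, of radii $s_l$, whose fivefold enlargements cover $\{h\ge k\}$. Then
$$\sigma(\{h\ge k\})\le5\sum_l s_l\le5\Bigl(\sum_l s_l^{1/2}\Bigr)^2\le Ck^{-2}.$$
The same holds for $-h$. Sum over $k$ and use $\sigma(B)\le1$. ∎

**Lemma 2.2.** *Let $\Omega$ be an open Euclidean ball or $\mathbb R^n$, and let $h$ be $\tau$-thin on $3\Omega$. There is a locally Lipschitz $X:\Omega\to\mathbb R^n$ with $|DX-hI|\le C(n)\tau$ almost everywhere.*

*Proof.* We first show that every closed polygon $\gamma$ in $\Omega$ satisfies
$$\Bigl|\int_\gamma h\,dx_i\Bigr|\le K\tau\,\operatorname{length}(\gamma),\qquad K=K(n). \tag{2.2}$$
It suffices to prove the bound $K\tau m\varepsilon$ for closed polygons with $m$ edges of length at most $\varepsilon$. Indeed, (2.2) then follows by subdividing and letting $\varepsilon\to0$. We use induction on $m$; the case $m=1$ is trivial.

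Let the vertices be $p_0,\dots,p_m=p_0$, with $m\geq 2$. Let $k\ge2$ be the least integer such that
$$|p_{a+k}-p_a|\le\varepsilon\lfloor k/2\rfloor\quad\text{for some }0\le a\le m-k.$$
It exists because $k=m$ qualifies. Let $\gamma'$ be the arc $p_a,\dots,p_{a+k}$ closed by its chord. Let $\gamma''$ be $\gamma$ with this arc replaced by the chord, divided into $\lfloor k/2\rfloor$ equal edges. Then $\int_\gamma=\int_{\gamma'}+\int_{\gamma''}$, and $\gamma''$ has $m-\lceil k/2\rceil$ edges.

By minimality of $k$,
$$|p_b-p_{b'}|\ge\varepsilon\lfloor(b'-b)/2\rfloor\qquad(a\le b<b'<a+k).$$
So at most $4s/\varepsilon+6$ edges of the arc meet a given ball of radius $s$. Each contributes length at most $\min(\varepsilon,2s)$. Including the chord, $\gamma'$ has length at most $18s$ in that ball.

Also, $\gamma'$ lies in a closed ball of radius at most $k\varepsilon$ contained in $3\Omega$. Since $\int_{\gamma'}dx_i=0$, Lemma 2.1 gives $|\int_{\gamma'}h\,dx_i|\le C_1\tau k\varepsilon$. The induction closes with $K=2C_1$.

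Now fix $o\in\Omega$ and define
$$X_i(x)=\inf_\gamma\Bigl\{\int_\gamma h\,dx_i+K\tau\operatorname{length}(\gamma)\Bigr\},$$
where $\gamma$ runs over polygonal paths in $\Omega$ from $o$ to $x$. Closing $\gamma$ by a segment and using (2.2) shows that the infimum is finite. Appending segments gives
$$\Bigl|X_i(y)-X_i(x)-\int_{[x,y]}h\,dx_i\Bigr|\le K\tau|x-y|.$$
Thus $X_i$ is locally Lipschitz and $|\nabla X_i-he_i|\le K\tau$ almost everywhere. ∎

**Lemma 2.3.** *Let $h$ be $\tau$-thin on $M$, with $\mu(\{h=0\})\ge2^{-n-1}\mu(M)$. There is a smooth vector field $X$ with*
$$|X|+|\nabla X-h\,\mathrm{Id}|\le C_0\tau,\qquad C_0=C_0(g_0).$$

*Proof.* For an integer $k\geq1$, the function $\psi=\min(|h|,k\tau)/(k\tau)$ vanishes on a set of definite measure and has $\|\nabla\psi\|_n^n\le2/k$. The Sobolev–Poincaré inequality $\|\psi\|_{4n^2}\le C\|\nabla\psi\|_n$ gives $\mu(\{|h|\ge k\tau\})\le Ck^{-4n}$. Hence $\|h\|_{2n}\le C\tau$.

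Fix finitely many charts, each defined near the Euclidean ball $\overline{B_3}$, such that the images of $B_{1/2}$ cover $M$. In each chart $h$ is $C\tau$-thin for the Euclidean metric. Lemma 2.2 gives $X^\alpha$ on $B_1$ with $|DX^\alpha-hI|\le C\tau$, and we may assume $X^\alpha(0)=0$. Morrey's inequality gives
$$|X^\alpha|\le C\|DX^\alpha\|_{2n}\le C\tau.$$
As $h$ is uniformly continuous, a sufficiently fine mollification satisfies both bounds on $B_{1/2}$, with a larger $C$.

Set $X=\sum\chi_\alpha X^\alpha$ for a fixed subordinate partition of unity. The terms of $\nabla X$ containing $\nabla\chi_\alpha$ or Christoffel symbols are bounded by $C\max_\alpha\|X^\alpha\|_\infty\le C\tau$. The remaining terms add up to $h\,\mathrm{Id}+O(\tau)$. ∎

## 3. Proof of Theorem C

Thinness is preserved, up to constants, by quasiconformal maps. This lets us integrate the fields of Section 2.

**Proposition 3.1.** *There are $\tau_0,C>0$, depending only on $g_0$, with the following property. Let $h$ be $\tau$-thin on $M$, with $\tau\le\tau_0$ and $\mu(\{h=0\})\ge\mu(M)/2$. Then there is a diffeomorphism $\Phi$, isotopic to the identity, with*
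$$\bigl|\log|D\Phi(x)\xi|-h(x)\bigr|\le C\tau\qquad\text{for all unit }\xi\in T_xM.$$
*The same conclusion holds on $\mathbb R^n$, with $\Phi(0)=0$ and dimensional constants, for every $\tau$-thin $h$ that is constant outside a compact set.*

*Proof.* Let $\eta=4^nC_0\tau$, and choose $\tau_0$ so that $2\eta\le\log2$. For $t\in[0,1]$, call a diffeomorphism $\Phi$ *$t$-good* if
$$\bigl|\log|D\Phi(x)\xi|-th(x)\bigr|\le2\eta t\qquad\text{for all unit }\xi.$$
The identity is $0$-good. We show how to increase $t$ by a step that does not depend on $t$ or $\Phi$.

Let $\Phi$ be $t$-good and put $\tilde h=h\circ\Phi^{-1}$. The singular values of $D\Phi$ lie in $[e^{th}/2,2e^{th}]$. Changing variables,
$$\int_{\{a<\tilde h<a+\tau\}}|\nabla\tilde h|^n\le4^n\tau^n,\qquad \mu(\{\tilde h=0\})\ge2^{-n-1}\mu(M).$$
Moreover $|\nabla\tilde h|\le H:=2e^{\|h\|_\infty}\|\nabla h\|_\infty$. Since $\tilde h$ is $4^n\tau$-thin, Lemma 2.3 gives a smooth $X$ with $|X|+|\nabla X-\tilde h\,\mathrm{Id}|\le\eta$. Its flow $\Psi_s$ satisfies
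$$|\tilde h\circ\Psi_s-\tilde h|\le\eta\qquad\text{for }0\le s\le s_0:=(1+H)^{-1}. \tag{3.1}$$

Let $e$ be the unit vector in the direction of $D(\Psi_s\circ\Phi)\xi$. Then
$$\frac d{ds}\log|D(\Psi_s\circ\Phi)\xi|=g_0(\nabla_eX,e).$$
The right side is within $\eta$ of $\tilde h(\Psi_s\Phi(x))$, hence within $2\eta$ of $h(x)$. So $\Psi_s\circ\Phi$ is $(t+s)$-good for $s\le\min(s_0,1-t)$. Finitely many steps reach $t=1$.

On $\mathbb R^n$, take $X$ from Lemma 2.2, mollify it, and subtract $X(0)$. Then $|DX-\tilde hI|\le\eta$ for a suitable dimensional $C_0$. Thus $|DX|\le\|h\|_\infty+\eta$, the flow is complete, and all our maps fix $0$. The gradient of $\tilde h$ is supported in a ball about $0$ whose radius depends only on $h$. So $|X\cdot\nabla\tilde h|$ is bounded independently of $t$ and $\Phi$, and (3.1) again holds with a uniform $s_0>0$. The rest is unchanged. ∎

**Lemma 3.2.** *Let $f$ be smooth, $E=\|\nabla f\|_n<\infty$, $\tau>0$ and $T\ge0$. There is a smooth $\theta:\mathbb R\to\mathbb R$, vanishing on $[-T,T]$, such that $h=\theta\circ f$ is $\tau$-thin and*
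$$|f-h|\le C(n)\,(T+\tau+E^n\tau^{1-n}).$$

*Proof.* Call $I_k=[k\tau,(k+1)\tau)$ *bad* if it meets $[-T,T]$ or if $\int_{\{f\in I_k\}}|\nabla f|^n>2^{-n-1}\tau^n$. The number $b$ of bad intervals is at most $2T/\tau+2+2^{n+1}(E/\tau)^n$.

Take $\beta\in C_c^\infty((0,1))$ with $0\le\beta\le2$ and $\int\beta=1$. Define
$$\theta(0)=0,\qquad\theta'(t)=\sum_{I_k\text{ not bad}}\beta(t/\tau-k).$$
Then $\theta$ is constant on each bad interval and increases by exactly $\tau$ on each other interval. Hence $|\theta(t)-t|\le(b+1)\tau$. An open interval of length $\tau$ meets the images of at most two intervals that are not bad. Therefore
$$\int_{\{a<h<a+\tau\}}|\nabla h|^n\le2\cdot2^n\cdot2^{-n-1}\tau^n=\tau^n.\qquad∎$$

**Proof of Theorem C.** Assume $E>0$, and let $\tau=\min(E,\tau_0)$.

(a) By the Poincaré and Chebyshev inequalities, $|f|\le T:=CE$ on at least half of $M$. Apply Lemma 3.2 and then Proposition 3.1. For unit $\xi$ we get
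$$\bigl|\log|D\Phi\,\xi|-f\bigr|\le C(E+\tau+E^n\tau^{1-n})\le C(E+E^n).$$

(b) If $f$ is smooth and constant outside a compact set, argue in the same way with $T=0$.

In general, choose such functions $f_k$ with $f_k\to f$ in $W^{1,n}_{\rm loc}$ and $\nabla f_k\to\nabla f$ in $L^n$. To obtain them, cut $f$ off to its mean on the annulus $\{k<|x|<2k\}$, use the Poincaré inequality there, and mollify. Trudinger's inequality gives $e^{f_k}\to e^f$ in $L^p_{\rm loc}$ for every finite $p$.

The corresponding maps $\Phi_k$ fix $0$, preserve orientation, and are uniformly quasiconformal. They are bounded in $W^{1,2n}_{\rm loc}$. A subsequence converges to a map $\Phi$, weakly in that space and locally uniformly. By convexity of the operator norm and weak continuity of Jacobians,
$$|D\Phi|\le Le^f,\qquad\det D\Phi\ge L^{-n}e^{nf}\quad\text{a.e.},$$
with $\log L\le C(E+E^n)$. So $\Phi$ is a nonconstant limit of uniformly quasiconformal homeomorphisms of $\mathbb R^n$, and is therefore one itself. Its least singular value is at least $L^{1-2n}e^f$. ∎

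The growth $E^n$ in (a) is optimal. For large $T$, a smoothing of $2\min(T,\log(1/d(\cdot,o)))$ has bounded mean and $E^n\approx T$. The associated volume is at least $ce^{nT}$, which forces $L\ge ce^T$.

**Proof of Corollary D.** Write $g=e^{2f}|dx|^2$. The proof of [ACT, Theorem 1.6], in §6 of that paper, shows under these hypotheses that $f=F+b$ with $\nabla F\in L^n(\mathbb R^n)$ and $b$ bounded. Apply Theorem C(b) to $F$. The singular values of $D\Phi$ are then comparable to the continuous function $e^f$. Both $\Phi$ and $\Phi^{-1}$ are Sobolev maps, being quasiconformal. Hence they are Lipschitz between $(\mathbb R^n,d_g)$ and Euclidean space. ∎

We will need some further properties of $\Phi$.

**Lemma 3.3.** *Let $f,\Phi$ be as in Theorem C(a), and let $B$ be a ball of radius $r\le r_0(g_0)$. With constants depending on $g_0$, an upper bound for $E$, and the exponents:*

1. *$\langle e^{q|f-\langle f\rangle_B|}\rangle_B\le C$ and $\int_Me^{q|f|}\le C$ for every finite $q$;*
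2. *$\operatorname{diam}\Phi(B)\le Cre^{\langle f\rangle_B}$;*
3. *$\Phi$ and $\Phi^{-1}$ are uniformly $\alpha$-Hölder for every $\alpha<1$.*

*Proof.* Part 1 follows from Trudinger's inequality. For $p>n$ we have
$$\int_B|D\Phi|^p\le C\int_Be^{pf},\qquad \int_M|D\Phi^{-1}|^p\le C\int_Me^{(n-p)f}.$$
Parts 2 and 3 now follow from part 1 and Morrey's inequality, applied to the functions $d(\Phi^{\pm1}(\cdot),y)$. ∎

## 4. A logarithmic gradient estimate, and Theorem A

If $v>0$ solves $-\Delta v=Vv$, integration by parts gives, for Lipschitz $\phi$,
$$\int|\nabla(v\phi)|^2=\int Vv^2\phi^2+\int v^2|\nabla\phi|^2. \tag{4.1}$$

**Proposition 4.1.** *Let $n\ge3$, and let $v>0$ be a smooth solution of $-\Delta v=Vv$ on $M$. Suppose that $\|V\|_{n/2}\le A$, and that for some $\delta\in(0,1)$,*
$$\int V\phi^2\le(1-\delta)\int|\nabla\phi|^2 \tag{4.2}$$
*for all Lipschitz $\phi$ supported in a ball of radius $R$. Then $\|\nabla\log v\|_n\le C(g_0,A,R,\delta)$.*

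*Proof.* Put $w=\log v$ and $a(x,r)=r^{2-n}\int_{B(x,r)}|\nabla w|^2$. We have
$$-\Delta w=|\nabla w|^2+V. \tag{4.3}$$

**Step 1: bounds at every scale.** Testing (4.3) with $\xi^2$ gives
$$\int\xi^2|\nabla w|^2\le4\int|\nabla\xi|^2+2\int|V|\xi^2.$$
Taking for $\xi$ a cutoff function, or $\xi=1$, we obtain
$$a(x,r)\le C,\qquad\|\nabla w\|_2\le C. \tag{4.4}$$
By the Poincaré and John–Nirenberg inequalities, there is a uniform $\sigma\in(0,1)$ with $\langle e^{\sigma|w-\langle w\rangle_B|}\rangle_B\le C$ on all small balls.

Consider small concentric balls with radii $r\le s<t\le2r$. By (4.1), (4.2) and the Sobolev inequality, followed by interpolation and Young's inequality,
$$\|v\|_{L^{2^*}(B_s)}\le\frac C{t-s}\|v\|_{L^2(B_t)}\le\frac12\|v\|_{L^{2^*}(B_t)}+\frac{C\|v\|_{L^\sigma(B_{2r})}}{(t-s)^{n(1/\sigma-1/2^*)}}.$$
The standard iteration over radii absorbs the first term on the right. Thus
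$$\langle v^{2^*}\rangle_{B_r}^{1/2^*}\le C\langle v^\sigma\rangle_{B_{2r}}^{1/\sigma}\le C\exp\langle w\rangle_{B_{2r}}. \tag{4.5}$$

**Step 2: smallness at good scales.** We claim that for each $\varepsilon>0$ there is $K\ge1$, depending only on $\varepsilon$ and the data, such that
$$r\le K^{-2}\ \text{ and }\ \int_{B(x,Kr)}|V|\le\frac{r^{n-2}}K\quad\Longrightarrow\quad a(x,r)\le\varepsilon. \tag{4.6}$$

Otherwise, take a counterexample for each $K=k\in\mathbb N$, and rescale it in normal coordinates so that $B(x,r)$ becomes the unit ball $B_1$. For large $k$ we obtain solutions $v_k=e^{w_k}$ with potentials $V_k$ on $B_k\subset\mathbb R^n$. The rescaled metrics converge smoothly on compact sets to the Euclidean metric. Normalize $\langle w_k\rangle_{B_1}=0$.

By (4.4), $w_k$ is bounded in $W^{1,2}_{\rm loc}$. By (4.5), $v_k$ is then bounded in $L^{2^*}_{\rm loc}$. Along a subsequence, $w_k\to w_\infty$ and $v_k\to e^{w_\infty}$, almost everywhere and in $L^2_{\rm loc}$.

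The potentials $V_k$ tend to $0$ in $L^1$ and are bounded in $L^{n/2}$. Since $1<2n/(n+2)<n/2$, they tend to $0$ in $L^{2n/(n+2)}$. Hence $V_kv_k\to0$ in $L^1_{\rm loc}$, and $e^{w_\infty}$ is a positive harmonic function on $\mathbb R^n$. It is constant, so $w_\infty=0$.

Now test (4.3), in the rescaled metrics, with a smooth cutoff $\xi\ge 1_{B_1}$:
$$\varepsilon\le\int\xi|\nabla w_k|^2=-\int w_k\Delta\xi-\int\xi V_k\longrightarrow0.$$
This contradiction proves (4.6).

**Step 3: there are few bad scales.** Fix $\varepsilon$ and $K$. Let $r_i=2^{-i}K^{-2}$ for $i\ge0$, and set
$$\Sigma_i=\Bigl\{x:\int_{B(x,Kr_i)}|V|>r_i^{n-2}/K\Bigr\}.$$
Choose $\kappa=\kappa(K,g_0)>0$ so that $\kappa r^{-2}\mu(B(x,Kr))\le r^{n-2}/(2K)$ for all $x,r$. For $x\in\Sigma_i$,
$$\int_{B(x,Kr_i)\cap\{|V|>\kappa r_i^{-2}\}}|V|\ge\frac{r_i^{n-2}}{2K}.$$
Integrating in $x$ gives $\mu(\Sigma_i)\le C_Kr_i^2\int_{\{|V|>\kappa r_i^{-2}\}}|V|$.

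Put $T=\sum_ir_i^{-1}1_{\Sigma_i}$. Summing geometric series,
$$\int T^n\le2^n\sum_ir_i^{-n}\mu(\Sigma_i)\le C_K\int|V|\sum_{i:\ r_i^{-2}<|V|/\kappa}r_i^{2-n}\le C_K\int|V|^{n/2}. \tag{4.7}$$

**Step 4: absorption.** Let $C_*$ denote constants depending only on $g_0$. Put
$$\mathcal I\phi(x)=\int d(x,y)^{1-n}\phi(y)\,d\mu(y),$$
and let $\mathcal M$ be the Hardy–Littlewood maximal function of $|\nabla w|^2$. The gradient bound for the Green function of $\Delta$, together with (4.3), gives
$$|\nabla w|\le C_*\mathcal I(|\nabla w|^2)+C_*\mathcal I|V|.$$
A dyadic decomposition gives
$$\mathcal I(|\nabla w|^2)(x)\le K^{2n-2}\|\nabla w\|_2^2+2^{n-1}\sum_i\frac{a(x,r_i)}{r_i}.$$
By (4.4), the indices with $x\in\Sigma_i$ contribute at most $CT(x)$. For the other indices, (4.6) gives $a(x,r_i)\le\min(\varepsilon,C_*r_i^2\mathcal M(x))$. They therefore contribute at most $C_*\sqrt{\varepsilon\mathcal M(x)}$.

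Since $n/2>1$, the maximal theorem gives $\|\sqrt{\mathcal M}\|_n\le C_*\|\nabla w\|_n$. The Hardy–Littlewood–Sobolev inequality gives $\|\mathcal I|V|\|_n\le C_*A$. With (4.7),
$$\|\nabla w\|_n\le C_*\sqrt\varepsilon\,\|\nabla w\|_n+C(K,g_0,A).$$
Choose $\varepsilon$ with $C_*\sqrt\varepsilon\le1/2$. ∎

**Proof of Theorem A.** Write $g=u^{4/(n-2)}g_0$ and $c_n=4(n-1)/(n-2)$. The Yamabe equation reads
$$-\Delta u=Vu,\qquad c_nV=S_gu^{4/(n-2)}-S_{g_0}. \tag{4.8}$$
Condition (I) bounds $\|V\|_{n/2}$. The sharp Sobolev inequality of Hebey and Vaugon [HV] states that
$$Y\|\phi\|_{2^*}^2\le c_n\|\nabla\phi\|_2^2+C(g_0)\|\phi\|_2^2.$$
If $\phi$ vanishes outside a set $Z$, Hölder's inequality therefore gives
$$\begin{aligned}
c_n\int|\nabla\phi|^2&\ge\bigl(Y-C\mu(Z)^{2/n}\bigr)\|\phi\|_{2^*}^2,\\
c_n\int V\phi^2&\le\bigl(\nu_g(Z)^{2/n}+C\mu(Z)^{2/n}\bigr)\|\phi\|_{2^*}^2 .
\end{aligned}\tag{4.9}$$
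Under (II$_0$), these imply (4.2) after decreasing $R$ and $\delta$ in a controlled way. Proposition 4.1 bounds $\|\nabla f\|_n$, and (4.3) then bounds $\|\Delta f\|_{n/2}$. The volume normalization, with Jensen's and Trudinger's inequalities, bounds $|\langle f\rangle_M|$. The Calderón–Zygmund estimate gives part 2.

Theorem C(a), applied to $f-\langle f\rangle_M$, gives part 1. Lemma 3.3(3) then gives the Hölder bounds in part 3. Finally, [ACT, §5.3] proves that $\|\nabla f\|_n\le E$ makes $e^{nf}$ strong $A_\infty$, with constants depending only on $g_0$ and $E$. ∎

## 5. The bubble model

We now prove the positive statement of Theorem B. Keep $u,V$ as in (4.8). Only (I) is used in §5.1 and §5.2.

### 5.1 Reduction to finitely many regular potentials

For small $\varepsilon>0$, each point of $M$ is the centre of a small ball on which $\int(1+|V|)^{n/2}=\varepsilon$. By the Besicovitch covering theorem [Fe, 2.8.9 and 2.8.14], some of these balls $B_j=B(x_j,r_j)$, $1\le j\le m$, cover $M$ with multiplicity at most $C(g_0)$. In particular $m\le C/\varepsilon$. The Hölder and Sobolev inequalities give
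$$\int_{B_j}|V|\phi^2\le C(g_0)\,\varepsilon^{2/n}\int_{B_j}\bigl(|\nabla\phi|^2+r_j^{-2}\phi^2\bigr).$$
Choose smooth $Q_j$ with $r_j^{-2}1_{B_j}\le Q_j\le r_j^{-2}1_{2B_j}$, and put $Q=\sum Q_j$. Fixing $\varepsilon=\varepsilon(g_0)$ small, we get
$$m\le C,\qquad\|Q\|_{n/2}\le C,\qquad\int(V-Q)\phi^2\le\frac12\int|\nabla\phi|^2\quad\text{for all }\phi.$$

Let $v>0$ be a first eigenfunction of $-\Delta-V+Q$, with eigenvalue $\lambda$. Pairing with $u$ gives $\lambda\int uv=\int Quv$, so $\lambda\ge0$. The Rayleigh quotient of a constant gives $\lambda\le C$.

Thus $-\Delta v=(V-Q+\lambda)v$, and this potential satisfies (4.2) with $\delta=1/4$ on balls of a uniform small radius. Let $F=\frac2{n-2}\log v$, and normalize $v$ so that $\langle F\rangle_M=0$. By Proposition 4.1, $\|\nabla F\|_n\le C$.

Let $\Phi$ be the diffeomorphism given by Theorem C(a) for $F$. Put
$$\hat g=\Phi_*(e^{2F}g_0),\qquad\psi=(u/v)\circ\Phi^{-1}.$$
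Then
$$\hat g\asymp_Cg_0,\qquad\Phi_*g=\psi^{4/(n-2)}\hat g. \tag{5.1}$$
It remains to compare $\psi$ with a model function $U$.

The identity $-\operatorname{div}(v^2\nabla(u/v))=(Q-\lambda)uv$ becomes
$$(-\Delta_{\hat g}+P+1)\psi=\sum_{j=0}^mW_j\psi, \tag{5.2}$$
where
$$P=(\lambda e^{-2F})\circ\Phi^{-1},\qquad W_0=1,\qquad W_j=(Q_je^{-2F})\circ\Phi^{-1}\quad(j\ge1).$$
The Jacobian of $\Phi$ is comparable to $e^{nF}$. So Lemma 3.3(1) gives $\|P\|_n\le C$ and, for $j\ge1$,
$$\|W_j\|_n^n\le Cr_j^{-2n}\int_{2B_j}e^{-nF}\le C\bigl(r_je^{\langle F\rangle_{2B_j}}\bigr)^{-n}.$$
For $j\geq1$ set $y_j=\Phi(x_j)$ and $\rho_j=\min(1,C'r_je^{\langle F\rangle_{2B_j}})$, with $C'$ a large uniform constant. Set $\rho_0=1$, and choose any $y_0$. By Lemma 3.3(2), for all $0\le j\le m$,
$$W_j\ge0,\qquad\operatorname{supp}W_j\subset\overline B(y_j,\rho_j),\qquad\|W_j\|_n\le C/\rho_j. \tag{5.3}$$

### 5.2 Comparison with a sum of bubbles

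The Green function $G$ of $-\Delta_{\hat g}+P+1$ satisfies
$$G(x,y)\approx d(x,y)^{2-n}. \tag{5.4}$$
To see this, let $z>0$ be the first eigenfunction of $-\Delta_{\hat g}+P$, with $\max z=1$. Its eigenvalue $\lambda'$ lies in $[0,C]$. The Harnack inequality for uniformly elliptic equations with potential bounded in $L^p$, $p>n/2$ [Se], gives $z\ge c$.

Conjugation by $z$ turns our operator into $\mathcal L+1+\lambda'$, where $\mathcal L=-z^{-2}\operatorname{div}_{\hat g}(z^2\nabla_{\hat g}\,\cdot)$ is uniformly elliptic on $(M,g_0)$. By [SC], the heat kernel of $\mathcal L$ satisfies
$$ct^{-n/2}e^{-Cd^2/t}\le p_t\le Ct^{-n/2}e^{-cd^2/t}\qquad(0<t\le1).$$
The semigroup property gives $p_t\le C$ for $t\ge1$. Integrating against $e^{-(1+\lambda')t}dt$ proves (5.4).

Define
$$s_j=\rho_j+d(\cdot,y_j),\qquad a_j=\int W_j\psi\,d\mu,\qquad U_j=a_js_j^{2-n},\qquad U=\sum_{j=0}^mU_j.$$
Since $1\le s_0\le2$, the term $U_0$ is comparable to a constant. For $q=n/(n-1)$ and $0<t\le1$,
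$$\langle U_j^q\rangle_{B(x,t)}^{1/q}\le Ca_j\bigl(t+s_j(x)\bigr)^{2-n}\le CU_j(x). \tag{5.5}$$
Indeed, if $s_j(x)\ge2t$, then $s_j\ge s_j(x)/2$ on the ball. Otherwise the ball lies in $B(y_j,3t)$, and we integrate $d(\cdot,y_j)^{(2-n)q}$, using $(n-2)q<n$.

**Lemma 5.1.** $\psi\approx U$.

*Proof.* By (5.2) and (5.4),
$$\psi(x)\approx\sum_j\int d(x,y)^{2-n}W_j(y)\psi(y)\,d\mu(y).$$
On $\operatorname{supp}W_j$ we have $d(x,y)\le s_j(x)$. This gives $\psi\ge cU$.

Let $\Theta=\max(\psi/U)$ and $0<\theta<1$. Split the $j$-th integral at $d(x,y)=\theta\rho_j$. In the outer part, on $\operatorname{supp}W_j$, we have $s_j(x)\le(1+2/\theta)d(x,y)$. So that part is at most $C_\theta U_j(x)$.

By Hölder's inequality, (5.3) and (5.5),
$$\int_{B(x,t)}W_j\psi\le C\Theta\rho_j^{-1}t^{n-1}U(x).$$
Multiplying by $t^{2-n}$ and summing over $t=2^{-i}\theta\rho_j$ bounds the inner part by $C\theta\Theta U(x)$. Since $m\le C$, we conclude that $\Theta\le C_\theta+C\theta\Theta$. Choose $\theta$ small. ∎

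### 5.3 Reduction to $N$ bubbles

**Lemma 5.2.** *Assume (II$_N$). Let $U=\sum_{j=0}^ma_js_j^{2-n}$ be any function of the above form, with $\rho_0=1$ and $N+1\le m\le C$. Suppose $\Gamma^{-1}U\le\psi\le\Gamma U$. Then the same holds for a function of this form with $m-1$ in place of $m$, and with a constant $\Gamma'$ depending only on $\Gamma$ and the data.*

*Proof.* Replacing $a_0$ by $\max_ja_j$ changes $U$ by a bounded factor. So assume $a_0\ge a_j$ for all $j$. Put
$$d_{ij}=\rho_i+\rho_j+d(y_i,y_j).$$
Then $d_{ij}\le s_i+s_j$ and $s_i\le(d_{ij}/\rho_j)s_j$ on $M$.

Let $\varepsilon>0$ be small, to be chosen. Suppose $a_id_{ij}^{2-n}\ge\varepsilon a_j\rho_j^{2-n}$ for some $j\ge1$ and $i\ne j$. Then $U_i\ge\varepsilon U_j$ everywhere, and we can delete $U_j$. It remains to rule out the alternative
$$a_id_{ij}^{2-n}<\varepsilon a_j\rho_j^{2-n}\qquad\text{for all }j\ge1,\ i\ne j. \tag{5.6}$$
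We show that (5.6) forces each bubble to carry almost $Y^{n/2}$ of the measure $\nu_g$.

Let $0<\kappa<1/2$. Let $\chi$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and be affine in between. For $1\le j\le N+1$ define
$$\phi_j=\min_{i\ne j}\chi\Bigl(\frac{U_i}{\kappa U_j}\Bigr),\qquad Z_j=\{\phi_j>0\}.$$
On $Z_j$ we have $U_i<2\kappa U_j$ for all $i\ne j$. So the sets $Z_j$ are disjoint. Taking $i=0$ and using $a_0\ge a_j$ gives
$$\operatorname{diam}Z_j\le C\kappa^{1/(n-2)}. \tag{5.7}$$

*The norm of $U\phi_j$.* By (5.5) and (5.6), for $i\neq j$ the mean of $U_i$ over $B(y_j,\rho_j)$ is at most $C\varepsilon a_j\rho_j^{2-n}$. On this ball $U_j\approx a_j\rho_j^{2-n}$. If $\varepsilon/\kappa$ is small, Chebyshev's inequality shows that $\phi_j=1$ on at least half of the ball. Hence
$$\|U\phi_j\|_{2^*}^2\ge ca_j^2\rho_j^{2-n}. \tag{5.8}$$

*The energy of $\phi_j$.* Let $A_{ij}=Z_j\cap\{\kappa U_j\le U_i\le2\kappa U_j\}$. Almost everywhere,
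$$|\nabla\phi_j|^2\le C\sum_{i\ne j}1_{A_{ij}}(s_i^{-2}+s_j^{-2}).$$
On $A_{ij}$ we have $U^2\le CU_j^2\le C\kappa^{-1}U_iU_j$. We claim that
$$\int_{A_{ij}}s_i^{2-n}s_j^{2-n}(s_i^{-2}+s_j^{-2})\le Cd_{ij}^{2-n}.$$

On $A_{ij}$, the ratio $s_i/s_j$ lies in $[t/2,2t]$ for some constant $t$. This is the only property of $A_{ij}$ we use, so by symmetry we may assume $t\le1$. Then the integrand is at most $Ct^{n-2}s_i^{2-2n}$, and $s_i\ge td_{ij}/3$. Since $\mu(\{s_i\le\ell\})\le C\ell^n$ for all $\ell>0$, we have $\int_{\{s_i\ge\ell\}}s_i^{2-2n}\le C\ell^{2-n}$. The claim follows.

Combining the claim with (5.6) and (5.8),
$$\int U^2|\nabla\phi_j|^2\le\frac C\kappa\sum_{i\ne j}a_ia_jd_{ij}^{2-n}\le C\frac\varepsilon\kappa\|U\phi_j\|_{2^*}^2.$$

*Conclusion.* The last inequality compares the Dirichlet energy and the $L^{2^*}$ norm of $\phi_j$ in the metric $U^{4/(n-2)}g_0$. By (5.1), this metric is comparable to $\Phi_*g$, with a constant depending on $\Gamma$. So $\varphi_j=\phi_j\circ\Phi$ satisfies
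$$\int u^2|\nabla\varphi_j|^2\le C_\Gamma\frac\varepsilon\kappa\|u\varphi_j\|_{2^*}^2.$$
Apply (4.1) and (4.9) to $u\varphi_j$, which vanishes outside $Z_j'=\Phi^{-1}(Z_j)$. This gives
$$Y\le\nu_g(Z_j')^{2/n}+C\mu(Z_j')^{2/n}+C_\Gamma\,\varepsilon/\kappa.$$
By (5.7) and Lemma 3.3(3), $\operatorname{diam}Z_j'\to0$ uniformly as $\kappa\to0$. Choose first $\kappa$ and then $\varepsilon$ so small that each $Z_j'$ lies in a ball of radius $R$ and
$$\nu_g(Z_j')>Y^{n/2}-\frac\delta{N+1}.$$
These $N+1$ sets are disjoint, which contradicts (II$_N$). ∎

Start from Lemma 5.1, and apply Lemma 5.2 until at most $N$ bubbles remain. The number of steps is bounded by the data. Finally, replace $U_0$ by the constant $a_0$. By (5.1), $g\asymp_L\Phi^*g_U$, as required. ∎

## 6. Sharpness

We show that Theorem B fails for $\delta=0$, using the bubble-gluing idea of [CGW].

Let $M$ be a flat torus, and fix disjoint Euclidean balls $B(p_k,2r_0)$, $1\le k\le N+1$. Let $\chi$ be a smooth cutoff, supported in $B(0,2r_0)$ and equal to $1$ on $B(0,r_0)$. For small $t>0$ put $\beta=t^{(n-2)/2}$ and
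$$b_t(x)=\Bigl(\frac t{t^2+|x|^2}\Bigr)^{\frac{n-2}2},\qquad u_t=1+\sum_k(\chi b_t)(\cdot-p_k),\qquad g_t=u_t^{\frac4{n-2}}g_0.$$
The metric $b_t^{4/(n-2)}|dx|^2$ is round, with scalar curvature $4n(n-1)$. Also $b_t\le1/\beta$. On $B(p_k,r_0)$, therefore,
$$0\le S_{g_t}u_t^{\frac4{n-2}}=4n(n-1)\,b_t^{\frac4{n-2}}\frac{b_t}{1+b_t}\le\frac{4n(n-1)\,b_t^{4/(n-2)}}{1+\beta}.$$
Outside these balls, $S_{g_t}u_t^{4/(n-2)}=O(\beta)$. Since $n/2>1$, for small $t$,
$$\int|S_{g_t}|^{n/2}d\mu_{g_t}\le\frac{(N+1)Y^{n/2}}{(1+\beta)^{n/2}}+O(\beta^{n/2})<(N+1)Y^{n/2}.$$
So (I) holds uniformly, and (II$_N$) holds with $\delta=0$.

The volumes of $g_t$ are bounded. On the annuli $\sqrt t\le|x-p_k|\le3\sqrt t$ we have $u_t\le2$. Cutting off in these annuli gives $N+2$ Lipschitz functions $\phi_0,\dots,\phi_{N+1}$ with disjoint supports, one for each bubble and one for the complement. Each has $g_t$-Dirichlet energy $O(\beta)$ and equals $1$ on a set of $g_t$-volume at least $c$.

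Suppose that, along a sequence $t\to0$, the metrics $g_t$ were uniformly bi-Lipschitz to models with at most $N$ bubbles. Write $U\approx\sum_{j=0}^mU_j$ as in §5.2, with $m\le N$, and transport the $\phi_k$ to the model. For each $k$ there is $j$ with
$$\int_{\{\phi_k=1\}}U_j^{2^*}\ge c.$$
By the pigeonhole principle, two indices $k\ne l$ share the same $j$.

We have $\int_MU_j^{2^*}\approx a_j^{2^*}\rho_j^{-n}$, and this integral is bounded above and below. Hence $a_j^2\rho_j^{2-n}\approx1$. The integral of $U_j^{2^*}$ outside $B=B(y_j,K\rho_j)$ is then at most $CK^{-n}$. For a fixed large $K$, both $\{\phi_k=1\}$ and $\{\phi_l=1\}\subset\{\phi_k=0\}$ therefore meet $B$ in $\mu$-measure at least $c\rho_j^n$.

On $B$ we have $U_j^2\ge c\rho_j^{2-n}$. The Poincaré inequality on $B$ now gives
$$\int U^2|\nabla\phi_k|^2\ge c\rho_j^{2-n}\int_B|\nabla\phi_k|^2\ge c.$$
This contradicts the energy bound $O(\beta)$ and completes the proof of Theorem B. The case $N=0$ shows that the threshold in Theorem A is sharp. ∎
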